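# Discriminantal bundles, orbifold configuration spaces, and elliptic arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the space of $n$ distinct ordered points on an oriented two-dimensional orbifold is aspherical whenever the underlying surface is not a sphere. The same holds on a sphere with at least three cone points when $n\ge4$. This extends the theorem of Fadell and Neuwirth to orbifolds, where their projections are no longer fibrations, and settles Roushon's asphericity problem for oriented orbifolds except for three points on a sphere. It follows that the elliptic arrangements of types $B_n$ and $D_n$ are $K(\pi,1)$ for all $n$. So, for $n\geq 4$, are the mirror arrangements of the groups $G(e,p,n)$ acting on powers of elliptic curves.

**Contents.** 1. Introduction. 2. A gluing criterion. 3. Orbifold discriminantal bundles. 4. Rotation numbers. 5. The disk with two poles. 6. Aspherical arrangements.

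## 1. Introduction

Let $\Sigma$ be a connected oriented surface of finite type without boundary. Let $O$ be the orbifold obtained by making distinct points $p_1,\dots,p_k$ into cone points of orders $e_1,\dots,e_k\ge2$. Its configuration space is the orbifold
$$F_n(O)=\{(z_1,\dots,z_n)\in O^n\mid z_i\ne z_j\text{ for }i\ne j\}.$$
If $O$ is the quotient of a surface $S$ by a discrete group $G$, then $F_n(O)$ is covered by the manifold
$$\{u\in S^n\mid Gu_i\ne Gu_j\text{ for }i\ne j\}.$$
This is the complement of an arrangement of hypersurfaces, locally a product of monomial reflection arrangements $\{u_i^e=u_j^e\}$. We study the $K(\pi,1)$ problem for these arrangements.

Without cone points, forgetting a point is a bundle projection [FN]. Cohen, Falk and Randell [CFR] pull such bundles back to arrangement complements to obtain their *discriminantal bundles*, whose fibers are configuration spaces of punctured planes. When the punctures are filled by cone points, the inductive argument of [FN] fails: see [Fl].

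Several cases are known by other means. The plane with one cone point gives the reflection arrangement of $G(e,e,n)$, treated in [Br, Na]. Allcock [A1] identified other planar orbifolds with the affine types $\widetilde B_n$ and $\widetilde D_n$, which are aspherical by [CMS] and [PS]. Roushon [Ro] asked whether $F_n(O)$ is aspherical whenever $O$ is. The question includes the $K(\pi,1)$ problem for the elliptic root systems of classical type [vdL, Sa]. These lie outside the $K(\pi,1)$ conjecture for Artin groups, a proof of which is announced in [OAI].

In Theorem 6.1.1 we prove that $F_n(O)$ is aspherical if $\Sigma\ne S^2$, and also if $\Sigma=S^2$, $k\ge3$ and $n\ge4$. Our method does not settle the case of three points on a sphere: see Remark 6.1.2. It also says nothing about linearity, the main concern of [CFR].

The total space of the orbifold discriminantal bundle fibers in two ways. In Section 3 we use this to exchange the moving points with the cone points, and then cut the surface into pieces containing at most two of the $z_i$. For one cone point this exchange is Brieskorn's fibration [Br]. The pieces are reassembled by the criterion of Section 2. That criterion is a form of Haettel's lattice criterion [Ha], which has been applied to Artin groups and real arrangements in [Hu, GH, HH].

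The main work is to verify a Helly property for each piece. In Section 4 we do this for an annulus, by computing a rotation number in two ways. In Section 5 we treat the disk, using linking numbers as well, together with retractions obtained by deleting hypersurfaces, as in [CFR, §3] and [GP]. Section 6 contains the applications.

Homotopy-theoretic statements about an orbifold refer to its classifying space.

## 2. A gluing criterion

### 2.1. Sheets and faces

**Definition 2.1.1.** A poset of finite height with a least element is *flag* if every subset whose elements are pairwise bounded above has a least upper bound, or *join*.

By induction, it is enough to check that two elements with an upper bound have a join, and that three pairwise bounded elements have an upper bound.

Let $\mathcal X$ be a finite poset. Let $M$ be a connected, locally contractible space with an open cover $\{U_x\}_{x\in\mathcal X}$, such that $U_\sigma=\bigcap_{x\in\sigma}U_x$ is nonempty exactly when $\sigma$ is a chain.

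A *sheet* of type $x$ is a universal cover of $U_x$. A *face* of type $y$ in it is a component of the preimage of $U_x\cap U_y$. The face is *upper* if $y\ge x$ and *lower* if $y\le x$. For two upper faces or two lower faces, write $\alpha\le\beta$ if they meet and the type of $\alpha$ lies between $x$ and the type of $\beta$.

### 2.2. Construction of a contractible cover

**Theorem 2.2.1.** *Suppose that:*

1. *each nonempty $U_\sigma$ is connected and aspherical, and is $\pi_1$-injective in $U_x$ for $x\in\sigma$;*
2. *if $x=\max\sigma=\min\tau$, then in a sheet of type $x$ each component over $U_\sigma$ meets each component over $U_\tau$ in a nonempty connected set;*
3. *two upper faces, or two lower faces, have empty or connected intersection;*
4. *the upper faces of a sheet form a flag poset, as do the lower faces.*

*Then $M$ is aspherical.*

We do not assume that $U_x$ is $\pi_1$-injective in $M$, so we give a direct proof. It is modelled on the constructions in [CCHO] and [De].

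*Proof.* Let $X,Y$ be sheets of types $x\le y$. An *arrow* $X\to Y$ is an isomorphism over $M$ from a face of $X$ of type $y$ to a face of $Y$ of type $x$. By (1), both faces are universal covers of $U_x\cap U_y$, so one pair of corresponding points determines an arrow.

By (2) and induction, the points that can be carried along a whole string of arrows form a nonempty connected set. This defines an associative composition, written from left to right. Arrows out of $X$, up to isomorphism of the target, are the upper faces of $X$. We have $\alpha\le\beta$ exactly when $\beta=\alpha\delta$, and $\delta$ is unique by (3). The dual statements also hold.

Consider a poset $B$ with a functor assigning sheets $X_b$ to its elements and arrows $f_{bc}$ to relations $b\le c$. Call $B$ *convex* if, for each $b$, the map $c\mapsto f_{bc}$ identifies $B_{\ge b}$ with an order ideal of upper faces closed under existing joins, and dually for $B_{\le b}$.

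Given a convex $B$, let $B'$ consist of the pairs $(b,\alpha)$, where $\alpha$ is an upper face of $X_b$ and $f_{bc}\le\alpha$ only for $c=b$. Represent each such $\alpha$ by an arrow, and assign its target to $(b,\alpha)$. Put
$$(b,\alpha)\le(c,\beta)\quad\text{if}\quad b\le c\ \text{ and }\ f_{bc}\beta=\alpha\delta\text{ for some }\delta,$$
and assign $\delta$ to this relation. We claim that $B'$ is convex and realizes every upper face.

Given $(b,\alpha)$ and $\delta$, closure under joins gives a greatest $c$ with $f_{bc}\le\alpha\delta$. It is the only $c$ for which the factorization $\alpha\delta=f_{bc}\beta$ gives an element $(c,\beta)$ of $B'$. It increases with $\delta$. Thus $B'_{\ge(b,\alpha)}$ is the full poset of upper faces.

Now fix $(c,\beta)$ and an arrow $\delta$ into its target. Suppose $\alpha\delta=f_{bc}\beta$ for some $b$ and some arrow $\alpha$. If $f_{bb'}\le\alpha$, then $b'\le c$ by the preceding paragraph, and we can cancel $f_{bb'}$. So we may assume $(b,\alpha)\in B'$.

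The least common left multiple of $\delta$ and $\beta$ has the form $\alpha_0\delta=f_{b_0c}\beta$ with $b\le b_0\le c$, because $B_{\le c}$ is an ideal. Then $\alpha=f_{bb_0}\alpha_0$, so $b=b_0$. Hence $(b,\alpha)$ is determined by $\delta$, compatibly with the orders.

It follows that $B'_{\le(c,\beta)}$ is identified with the ideal of right divisors of the arrows $f_{bc}\beta$. Suppose two of its elements $\delta,\delta'$ have a join. Then $\delta,\delta',\beta$ are pairwise bounded, hence bounded by (4). The corresponding arrows $f_{bc},f_{b'c}$ therefore have a join, which comes from $B_{\le c}$. So the ideal is closed under joins, and the claim is proved.

The map $(b,\alpha)\mapsto(b,1)$ is an order-preserving retraction of $B'$ onto $B$ lying below the identity. It is therefore a homotopy equivalence. Start with a single sheet, and apply this construction and its dual alternately. The union $B_\infty$ is contractible and realizes every face of every sheet exactly once.

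Glue the sheets $X_b$, $b\in B_\infty$, along the arrows. Two faces of $X_b$ through a common point correspond to comparable elements of $B_\infty$, so the gluing relation is transitive. The result is a covering space $E$ of $M$, in which the sheets of type $x$ are the components over $U_x$. Sheets intersect exactly along chains of $B_\infty$. Each intersection is a universal cover of some $U_\sigma$, hence contractible. By the nerve theorem, $E$ is weakly contractible. ∎

## 3. Orbifold discriminantal bundles

### 3.1. The two projections

Let $\mathcal T$ be the orbifold with underlying manifold $F_n(\Sigma)\times F_k(\Sigma)$ and cone order $e_j$ along each divisor $z_i=p_j$. By isotopy extension, both projections are bundle maps. The fiber over $p\in F_k(\Sigma)$ is $F_n(O)$.

Write $M$ for the fiber over $z\in F_n(\Sigma)$. In $M$ the points $p_j$ move and remain distinct, and $p_j$ sees every $z_i$ as a cone point of order $e_j$. We call the $z_i$ *poles*.

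**Proposition 3.1.1.** *Suppose $\Sigma\ne S^2$, or $n,k\ge3$. Then $F_n(O)$ is aspherical if and only if $M$ is.*

*Proof.* If $\Sigma\ne S^2$, both bases are aspherical [FN], so both fibers have the higher homotopy groups of $\mathcal T$. If $\Sigma=S^2$, divide by the free action of $\mathrm{PGL}_2(\mathbb C)$. The bases become the aspherical spaces $\mathcal M_{0,n}$ and $\mathcal M_{0,k}$. ∎

### 3.2. Cutting the surface

Remove from $\Sigma$ disjoint open annuli without poles, leaving *pieces* $\Sigma_0,\dots,\Sigma_r$ arranged in a row. Let $\Sigma'$ be a piece with $m$ poles. Let $O'$ be any orbifold with underlying surface $\Sigma'$ and finitely many interior cone points.

A *region* of $O'$ is the complement $D$ of an open collar of $\partial\Sigma'$, with no cone point on $\partial D$. Regions are taken up to isotopy fixing the cone points. A *block* is a region $D$ together with a component of the preimage of $F_m(D)$ in the universal cover of $F_m(O')$.

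There is one exception. If $D$ is a disk without cone points, we replace $F_m(D)$ by the space of infinitesimally small configurations centered at any regular point of $O'$. The components of its preimage are called *clusters*.

Order the blocks by reverse inclusion of regions and components, and place a block below the clusters that it meets. This gives a poset $\mathcal P(O',m)$.

**Definition 3.2.1.** The piece $\Sigma'$ is *good* if, for every $O'$:

- (G1) $F_m(O')$ is aspherical;
- (G2) blocks, clusters, and nonempty intersections of a block with a cluster are connected and simply connected;
- (G3) $\mathcal P(O',m)$ is flag.

**Proposition 3.2.2.** *If every piece is good, then $M$ is aspherical.*

*Proof.* Let $t\colon\Sigma\to[0,1]$ be $0$ on the even pieces, $1$ on the odd pieces, and the projection on the annuli. Let $\mathcal X$ be the set of maps $\{1,\dots,k\}\to\{0,\dots,r\}$. Put $x\le y$ if $y$ is obtained by moving some indices from even pieces to adjacent odd pieces.

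Let $U_x\subseteq M$ consist of the configurations which some level set $t=\tau$, with $0<\tau<1$, avoids and distributes according to $x$. The admissible $\tau$ form an interval. Thus $U_\sigma$ is nonempty exactly for chains, and we may fix the levels without changing its homotopy type.

It becomes a product of spaces $M(\Sigma_i)$, each defined like $M$ using some of the $p_j$, and configuration spaces of annuli. These are aspherical by (G1) and Proposition 3.1.1. In $U_x\simeq\prod_iM(\Sigma_i)$, a chain above $x$ confines points to nested collars in the even factors, and a chain below $x$ does so in the odd factors. This proves condition (2) of Theorem 2.2.1. It also reduces the other conditions to a single factor.

For that factor, consider triples $(z,p,\mathbf D)$. Here $\mathbf D$ is a nested sequence of regions, not taken up to isotopy, each containing all the poles, with the $p_j$ distributed in a prescribed way. Forgetting $\mathbf D$ is a map of bundles over the space of $z$'s, and also over the space of $p$'s. Its homotopy fiber can therefore be computed with either $z$ or $p$ fixed.

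With $z$ fixed, the space of nested collars avoiding $z$ is contractible. We obtain the inclusion into $M(\Sigma')$ that is under consideration.

With $p$ fixed, the space of sequences $\mathbf D$ has contractible components, unless the smallest region is a disk without cone points. In that case a component is homotopy equivalent to the regular part of the next region, or of $O'$ if there is none.

So the faces correspond to blocks and clusters. The intersection of a chain of faces corresponds to its last block, intersected with its cluster if it has one. Conditions (1), (3) and (4) now follow from (G2) and (G3). ∎

## 4. Rotation numbers

### 4.1. Lemmas on plane sets

**Lemma 4.1.1.** *Let $A_1,A_2,A_3\subset S^2$ be connected open sets with a common point. If two points outside their union are not separated by any $A_i\cup A_j$, then they are not separated by $A_1\cup A_2\cup A_3$.*

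*Proof.* Subdivide a loop in the union into arcs, each lying in one $A_i$. Join the two ends of each arc to the common point inside that $A_i$. This shows that $H_1$ of the union is generated by loops in the sets $A_i\cup A_j$. Apply Alexander duality. ∎

**Lemma 4.1.2.** *Let $D_1,D_2,\dots$ be closed disks in $\mathbb C$ with smooth boundaries. Let $(x,y)$ be a loop which is a concatenation of paths in the sets $\partial D_i\times\operatorname{int}D_i$. Suppose that at each junction the two boundaries cross transversally at $x$, and $y$ can be joined to $x$ through $\operatorname{int}(D_i\cap D_j)$.*

*Then the winding number of $y-x$ equals the rotation number of the inward normal at $x$, where the normal turns by less than $\pi$ at each junction.*

*Proof.* The angle from the inward normal to $y-x$ has a unique continuous real lift $\varphi_i$ on $\partial D_i\times\operatorname{int}D_i$ that vanishes when $y$ is close to $x$ on the normal. At a junction, $\varphi_i-\varphi_j$ is locally constant in $y$. Moving $y$ close to $x$ shows that it is the angle between the normals, taken in $(-\pi,\pi)$. So the angle has a continuous real lift along the whole loop. ∎

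We will uniformize the interior of a planar orbifold as $\mathbb H/\Gamma$, with $\Gamma$ convex cocompact. Write $\varpi\colon\mathbb H\to\mathbb C$ for the holomorphic quotient map onto the underlying plane domain. Fixed points of rotations in $\Gamma$ are also called cone points. A *lift* of a set $D$ is a component of $\varpi^{-1}(D)$.

Let $T\subset\mathbb H$ be a Jordan domain whose piecewise smooth boundary avoids the cone points. The argument principle for $\varpi'$ shows that $\varpi(\partial T)$, with $\partial T$ traversed counterclockwise, has rotation number
$$1+b(T),\qquad b(T)=\sum_{q\in T}(e_q-1).\tag{$\dagger$}$$

We also use an elementary fact about closed convex sets in $\mathbb H$. Suppose finitely many are arranged cyclically, exactly the consecutive ones meet, and no three meet. Then their complement has one bounded component, the *hole*. Its boundary runs once along each set, in cyclic order.

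### 4.2. Pieces with at most one pole

**Proposition 4.2.1.** *A piece with no poles and one boundary circle, other than a disk, is good.*

*Proof.* Only (G3) needs proof. The poset consists of isotopy classes of collars, ordered by inclusion. Represent their boundaries by geodesics in the complement of the cone points.

In the universal cover of $\Sigma'$, lift the collars $A_i$ to sets $\tilde A_i$ adjacent to one boundary line. If the collars are pairwise bounded, then $\tilde A_i\cap\gamma\tilde A_j=\emptyset$ for every deck transformation $\gamma$ moving that line. So loops in $\bigcup A_i$ are homotopic in $\Sigma'$ into the boundary. Filling in the complementary disks of $\bigcup A_i$ gives a collar. It lies in every geodesic upper bound, so it is the join. ∎

**Proposition 4.2.2.** *An annulus with one pole is good.*

*Proof.* Conditions (G1) and (G2) are clear, as is (G3) if there are no cone points.

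Embed the annulus in $\mathbb C\setminus\{0\}$, surrounding $0$. Represent a region $D$ by the closed set between an inner geodesic $c^-$ and an outer geodesic $c^+$, which may coincide. A block is then a convex lift $C$ of $D$.

If two blocks are bounded, then $D_1\cap D_2$ has a unique essential component, and $C_1\cap C_2$ is a lift of it. The convex core of that component, with its unique lift in $C_1\cap C_2$, is the join.

Let three blocks be pairwise bounded. Then no $c_i^-$ crosses any $c_j^+$. Suppose $C_1\cap C_2\cap C_3=\emptyset$. The hole $T$ is a geodesic triangle, whose sides lie either all over outer curves or all over inner curves. After an inversion, assume the former.

Each corner belongs to the essential component of $D_i\cap D_j$. So Lemma 4.1.2 applies to the disks bounded by the $c_i^+$, with $y=0$. It shows that the rotation number of $\varpi(\partial T)$ is its winding number about $0$. This is zero because $0\notin\varpi(T)$, contradicting $(\dagger)$.

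Hence there is a point $u\in C_1\cap C_2\cap C_3$. Its image lies in the essential component of each $D_i\cap D_j$. Apply Lemma 4.1.1 to the insides of the $c_i^-$ with the points $\varpi(u),\infty$, and to the outsides of the $c_i^+$ with the points $\varpi(u),0$. It follows that $\varpi(u)$ lies in the essential component of $D_1\cap D_2\cap D_3$. The lift of that component through $u$ gives an upper bound. ∎

**Corollary 4.2.3.** *If $\Sigma$ is an open annulus or a plane, then $F_n(O)$ is aspherical.*

*Proof.* Cut the annulus into parallel annuli with one pole each and two end pieces without poles. Apply Propositions 3.1.1 and 3.2.2.

Now embed a disk orbifold $D$ in an annulus orbifold $\mathbb H/\Gamma$. Let $C$ be a lift of $D$, with stabilizer $\Gamma_C$. Consider the inclusions
$$\{u\in C^n\mid\Gamma u_i\ne\Gamma u_j\}\subseteq\{u\in\mathbb H^n\mid\Gamma u_i\ne\Gamma u_j\}\subseteq\{u\in\mathbb H^n\mid\Gamma_Cu_i\ne\Gamma_Cu_j\}.\tag{$\ddagger$}$$
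The orbifold $\mathbb H/\Gamma_C$ is $D$ with a funnel attached. An isotopy compressing it into $D$ shows that the composite is a homotopy equivalence. So the first space, which covers $F_n(D)$, is a homotopy retract of an aspherical space. ∎

## 5. The disk with two poles

### 5.1. Boxes and diagonals

Let $O'=\mathbb H/\Gamma$ be a disk with at least one cone point, so that $\Gamma$ is a free product of finite cyclic groups. The orbifold $F_2(O')$ is covered by
$$Z=(\mathbb H\times\mathbb H)\setminus\bigcup_{\gamma\in\Gamma}L_\gamma,\qquad L_\gamma=\{(u,v)\mid u=\gamma v\}.$$
We call the $L_\gamma$ *diagonals*. Two of them meet exactly when they differ by an element of finite order.

The *tube* of $L_\gamma$ is its unit normal bundle, away from the other diagonals, attached to $Z$ as a boundary. Clusters are the components of the preimages of tubes in the universal cover of $Z$.

The convex core of a disk $D\subseteq O'$ containing a cone point is a point, a segment joining two cone points of order two, or a disk with geodesic boundary. We deal with finitely many disks at a time and thicken their cores by small generic amounts. We may then assume that:

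- the lifts of each disk are convex and pairwise disjoint;
- the boundaries are smooth and transverse, and two noncompact boundary curves in $\mathbb H$ meet at most once;
- the finitely many lifts under consideration have a common point only if their cores do.

The stabilizer $\Gamma_C$ of a lift is a free factor of $\Gamma$. A nonempty intersection of lifts is again a lift of a disk.

A block covers the intersection of $Z$ with a *box* $C\times C'$, where $C,C'$ are lifts of the same disk. The *diagonals of the box* are those meeting it, namely the $L_\gamma$ with $\gamma C'=C$. Two boxes sharing two diagonals intersect, since in each coordinate they contain a common axis or fixed point.

**Lemma 5.1.1.**

(a) *A box that misses $L_1$ meets at most one $L_x$ with $x$ of finite order.*

(b) *If $1\ne h\in\Gamma_C$ and $x\ne h$ has finite order, then $L_x\cap L_h\subseteq C\times C$.*

*Proof.* Both parts follow from this statement: if $x,x'$ have finite order and $1\ne x'x\in\Gamma_C$, then $x,x'\in\Gamma_C$.

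To prove it, let $o$ be the vertex fixed by $\Gamma_C$ in the tree of a free splitting. We have $xo=x'^{-1}o$. If $xo\ne o$, then $x$ and $x'$ both fix the midpoint of $[o,xo]$. So $x'x$ fixes an edge and is trivial. ∎

### 5.2. Common diagonals

**Lemma 5.2.1.** *Let $C_i$ be lifts of disks $D_i$, for $i=1,2,3$. Suppose $C_3'=h_1C_3=h_2C_3\ne C_3$ with $h_i\in\Gamma_{C_i}$. There is no Jordan domain, lying outside these four lifts, whose boundary consists in order of an arc of $\partial C_3$, a path $\beta_1$, an arc of $\partial C_3'$, and a path $\beta_2$, where each $\beta_i$ is either*

- *an arc of $\partial C_i$, or*
- *the shortest segment $\sigma_i$ from $C_3$ to $C_i$, followed by an arc of $\partial C_i$ and the segment $h_i\sigma_i$.*

*Proof.* If necessary, perturb $\sigma_i$ and its translate together to avoid cone points. Traverse the boundary clockwise. Its image has negative rotation number by $(\dagger)$, and each arc in it runs counterclockwise around its disk.

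Suppose $\beta_i$ is of the second kind. The rotations along the two segments cancel, and the four right angles contribute $-2\pi$. The arc makes at least one full turn around $D_i$. So the contribution is nonnegative, and the ends of $\beta_i$ have the same image in $\partial D_3$.

Suppose $\beta_i$ is of the first kind, with image running from $x$ to $x'$. Since $C_i\cap C_3'=h_i(C_i\cap C_3)$, both points are corners of one component of $D_i\cap D_3$. Choose $y$ in its interior. Let $\eta$ be the shortest counterclockwise arc of $\partial D_3$ from $x$ to $x'$.

If $x\ne x'$, join $y$ to these points by disjoint paths in the component. Comparing the sectors that the paths cut out shows that $\eta$ is homotopic in $\mathbb C\setminus\{y\}$ to the shortest counterclockwise arc of $\partial D_i$ from $x$ to $x'$. In either case $\varpi(\beta_i)\eta^{-1}$ has nonnegative winding number about $y$. By Lemma 4.1.2, the rotation along $\beta_i$, including its corners, is at least the rotation along $\eta$.

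The total is therefore at least the rotation of a closed counterclockwise path on $\partial D_3$. This is nonnegative, a contradiction. ∎

**Proposition 5.2.2.** *Let three boxes $C_i\times C_i'$ pairwise share diagonals $L_{ij}=L_{\gamma_{ij}}$. They have a common diagonal in each of the following cases.*

(a) *Neither triple $(C_i)$ nor $(C_i')$ has a hole.*

(b) *There are blocks $X_i$ over the boxes and clusters $\Lambda_{ij}$ over the $L_{ij}$ such that $\Lambda_{ij}$ meets $X_i$ and $X_j$.*

*Proof.* We have $\gamma_{ij}(C_i',C_j')=(C_i,C_j)$. If we translate the second triple so that $\gamma_{12}=1$, then $C_3'=h_1C_3=h_2C_3$ with $h_i\in\Gamma_{C_i}$.

*Two of the $C_i$ are disjoint.* Number them so that $d(C_1,C_2)$ is the largest of the three distances. By genericity it is strictly the largest. Normalize $\gamma_{12}=1$ and suppose $C_3'\ne C_3$. Consider the cycle $C_3,C_1,C_3',C_2$, inserting $\sigma_i$ and $h_i\sigma_i$ whenever $C_i$ misses $C_3$. We check that only consecutive members meet.

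- The segment $\sigma_1$ misses $C_2$ and $C_3'$, by comparing distances to $C_1$.
- Segments normal to a convex set can meet only if they lie on one ray. Hence $\sigma_1$ misses $\sigma_2$ and $h_1\sigma_1$.
- Suppose $y\in\sigma_1\cap h_2\sigma_2$, and say $d(y,C_3')\le d(y,C_3)$. Then $y$ lies on a shortest path from $C_1$ to $C_3'$, so $y\in h_1\sigma_1$. This was just excluded.

The remaining checks are symmetric. The hole of this cycle contradicts Lemma 5.2.1. So $C_3'=C_3$.

*Both triples have common points.* Let $u\in\bigcap C_i$ and $v\in\bigcap C_i'$. Their images lie in the same component of each $D_i\cap D_j$, hence of $\bigcap D_i$ by Lemma 4.1.1. Lifting a path between them gives $\gamma$ with $\gamma v\in\bigcap C_i$. Then $L_\gamma$ is common. This proves (a).

*There is a hole.* Assume (b), and suppose there is no common diagonal. By symmetry, let the first triple have a hole $T$, of area at least that of the second hole if there is one. Let $s_i$ be its side on $C_i$, and let $g_i\supseteq s_i$ be the corresponding boundary curve. No core is a point, so the $g_i$ are three proper lines crossing pairwise once. Call the side of $g_i$ containing $T$ *inner*.

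Let $u$ run counterclockwise around $\partial T$. Choose a loop $v$ with $v\in\operatorname{int}C_i'$ whenever $u\in s_i$. Then $(u,v)$ is a loop in $Z$. Its linking number $\ell(\gamma)$ with $L_\gamma$ is the winding number of $\gamma v-u$. The function $\varpi(u)-\varpi(v)$ has simple zeros along the diagonals, so Lemma 4.1.2 and $(\dagger)$ give
$$\sum_\gamma\ell(\gamma)=1+b(T).$$

The interior of $\gamma C_i'$ lies on one side of $g_i$. Straighten the three lines by a homeomorphism of the plane. Along $s_i$, the vector $\gamma v-u$ then stays in an open half-plane. If the three sides are all inner or all outer, then $\ell(\gamma)=1$. Otherwise these half-planes contain a common vector, and $\ell(\gamma)=0$.

If all three sides are outer, then $(\gamma C_i')$ has a hole containing $T$. By the choice of $T$ the two holes are equal, so $\gamma C_i'=C_i$ for all $i$. This is excluded. Hence exactly $1+b(T)$ elements $\gamma$ put all three lifts on inner sides. We show that there are at most $b(T)$.

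For such $\gamma$, the diagonal $L_\gamma$ misses all three boxes. By (b), the loop $(u,v)$ is homologous in $Z$ to a sum of loops in the boxes and in the tubes of the $L_{ij}$. Since $\ell(\gamma)\ne0$, the diagonal $L_\gamma$ meets some $L_{ij}$. Thus $\gamma=x\gamma_{ij}$, where $x\ne1$ is a rotation about a cone point $q$.

Say $ij=12$, and normalize $\gamma_{12}=1$. Then $C_3'$ is on the inner side of $g_3$, because the all-outer case is excluded.

The side of $g_i$ not containing $q$ is disjoint from its image under $x$. Indeed, $g_i$ and $xg_i$ are disjoint, and $x$ has finite order. If $q$ were on the outer side of $g_i$, this would put $xC_i'$ on the outer side too. Hence $q\in T$.

The three outer sides cover the circle at infinity with overlaps, and each has visual angle at most $2\pi/e_q$ from $q$. So $e_q=2$. Let $S_i$ be the open strip between $g_i$ and $xg_i$. Then $C_3'\subseteq S_3$.

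The corner $g_1\cap g_2$ lies in $S_3$. Otherwise $C_3'$, which meets both $C_1$ and $C_2$, would cross $T$ from $s_1$ to $s_2$. The part of $T$ between $C_3$ and $C_3'$ would then contradict Lemma 5.2.1.

It follows that $x(g_1\cap g_2)\in T$. So $xg_1$ enters $T$ and separates $g_1$ from the corner $g_2\cap g_3$. This corner is therefore not in $S_1$. Likewise $g_1\cap g_3\notin S_2$. Thus each $q\in T$ arises from at most one pair $ij$, and there are at most $b(T)$ elements $\gamma$. This is the required contradiction. ∎

### 5.3. Retractions

Let $Y$ be the set of regular points of $\mathbb H$, and let $N=Y\times S^1$ be the tube of $L_1$. For a lift $B$, let $Z_B=Z\cap(B\times B)$, and let $N_B$ be the part of $N$ over $B$. Write
$$\Pi_B=\pi_1(Z_B),\qquad\Phi=\pi_1(Y),\qquad\Phi_B=\pi_1(Y\cap B).$$
Let $C$ be a lift or the empty set, with $\Gamma_\emptyset=1$. Let $x_q$ be the rotation by $2\pi/e_q$ about $q$. Define $W_C\supseteq Z$ to be the complement of the diagonals $L_\gamma$ with $\gamma\in\Gamma_C\cup\{x_q\mid q\notin C\}$.

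**Lemma 5.3.1.** *The inclusion $Z_C\cup N\to W_C$ is a homotopy equivalence. So is $Z_{B\cap C}\cup N_B\to W_C\cap(B\times B)$, for every lift $B$.*

*Proof.* The statement is topological, and the second assertion is the first one for the orbifold $B/\Gamma_B$. We may therefore choose the hyperbolic structure freely.

Place the cone points at the leaves of a planar tree, with those of $\varpi(C)$ forming one branch. Realize the tree with very long geodesic edges meeting at fixed angles. All translation lengths are then at least $1$. The cone points of $\mathbb H$ are far from each other, and those outside $C$ are far from $C$.

Let $\mu(u,v)$ be the midpoint of $u$ and $v$. This identifies $\mathbb H\times\mathbb H$ with a plane bundle over $\mathbb H$, with zero section $L_1$. For $\gamma\ne1$, the set $\mu(L_\gamma)$ lies within a bounded distance of the axis or fixed point of $\gamma$. The bound depends only on the orders $e_j$.

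Hence there are disjoint sets, namely a convex neighborhood $E$ of $C$ and balls about the cone points outside $C$, off which $W_C$ is a trivial $\mathbb C^*$-bundle.

Over the ball about $q$, the diagonal $L_{x_q}$ is a graph over the fiber coordinate, by rotational symmetry. This part of $W_C$ is therefore homotopy equivalent to the torus over the boundary of the ball. Filling in all these diagonals, and using $(\ddagger)$, shows that the part over $E$ is homotopy equivalent to $Z_C$. The assertion follows. ∎

Taking $C=\emptyset$ gives a retraction
$$r\colon\pi_1(Z)\to\pi_1(N)=\Phi\times\mathbb Z,\qquad r(\Pi_B)=\Phi_B\times\mathbb Z.$$
So $N$ is $\pi_1$-injective, and $\Pi_B\cap\pi_1(N)=\Phi_B\times\mathbb Z$. Also $\Pi_B$ injects, by $(\ddagger)$. This proves (G2).

For general $C$ we obtain
$$\pi_1(W_C)=\Pi_C*_{\Phi_C\times\mathbb Z}(\Phi\times\mathbb Z).$$
If $B$ meets $C$, the image of $\Pi_B$ is generated by $\Pi_{B\cap C}$ and $\Phi_B\times\mathbb Z$. Each of these meets the edge group exactly in $\Phi_{B\cap C}\times\mathbb Z$. Thus the Bass–Serre tree of this subgroup embeds in that of $\pi_1(W_C)$. In particular $\Pi_B\cap\Pi_C=\Pi_{B\cap C}$. If $B$ misses $C$, the corresponding subtree is a single tube vertex.

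**Lemma 5.3.2.** *Let $X$ be a block and $L$ a diagonal of its box. There is a retraction $g$, from the set of clusters lying over diagonals of this box onto the set of clusters meeting $X$, with the following property.*

*Suppose a cluster $\Lambda$ over $L$ meets $X$ and a block $X'$. Let $\Lambda'$ be a cluster in the domain of $g$ that meets $X'$. If $X\cap X'\cap\Lambda=\emptyset$, then $g(\Lambda')=\Lambda$. Otherwise $g(\Lambda')$ meets $X\cap X'$.*

*Proof.* Translate so that $L=L_1$ and the boxes are $C\times C$ and $B\times B$. The universal cover of $W_C$ is, up to homotopy, a tree of spaces with block vertices and tube vertices. One vertex is $X$.

A cluster over $L_1$ maps to a tube vertex. For $1\ne h\in\Gamma_C$, the tube of $L_h$ in $W_C$ retracts into $C\times C$, by Lemma 5.1.1(b). So a cluster over $L_h$ determines a block vertex and a cluster meeting that block.

If this vertex is $X$, let $g$ be that cluster. In every other case let $g$ be the first tube vertex on the path from $X$.

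The block $X'$ maps into the subtree of spaces associated with $B$. This subtree contains $\Lambda$ and the vertex of $\Lambda'$. It contains $X$ exactly when $X\cap X'\cap\Lambda\ne\emptyset$. In that case its vertex space at $X$ is the component of $X\cap X'$ meeting $\Lambda$. Both conclusions follow. ∎

### 5.4. The Helly property

**Proposition 5.4.1.** *A disk with two poles is good.*

*Proof.* Condition (G1) is Corollary 4.2.3, and (G2) was proved above. Clusters are maximal and every block meets one. So a set of blocks is bounded exactly when they meet a common cluster.

Suppose two blocks share a cluster. If they are disjoint, that cluster is their only upper bound, by Lemma 5.3.2. Otherwise their intersection is connected, because $\Pi_B\cap\Pi_C=\Pi_{B\cap C}$. It meets a cluster over every common diagonal, so by Lemma 5.3.2 it meets every common cluster. If its disk contains a cone point, it is a block and is the join. If not, it meets exactly one cluster, which is the join.

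It remains to treat three blocks $X_i$ with clusters $\Lambda_{ij}$ over $L_{ij}$, as in Proposition 5.2.2(b). Their boxes have a common diagonal $L_0$. Subscripts such as $23$ will refer to intersections of boxes.

*Step 1. We may assume that each $L_{ij}$ is common to all three boxes.*

If $X_2\cap X_3\ne\emptyset$, we can choose $\Lambda_{23}$ over any common diagonal. Suppose $X_2\cap X_3=\emptyset$ and $L_{23}$ misses the first box. Translate so that $L_{23}=L_1$, and let $W=W_\emptyset$. Boxes $2$ and $3$ share two diagonals, so box $23$ is nonempty.

By Lemma 5.1.1(a), the first box meets at most one of the diagonals removed in $W$. Suppose it meets $L_x$, where $x$ fixes $q$. Apply Proposition 5.2.2(a) to box $1$, box $23$, and the box of a small disk about $q$. Their common diagonal must be $L_x$, again by Lemma 5.1.1(a). So we may take $L_0=L_x$.

Let $R$ be the union of the tube of $L_0$ and the part of the first box lying in $W$. In either case, loops in $R$ can be pushed in $W$ into the tube of $L_0$, and then into box $23$ by Lemma 5.1.1(b).

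Follow a path from $X_2$ to $X_3$ through $\Lambda_{12}$, $X_1$ and $\Lambda_{13}$. Loops in the tube of $L_{1j}$ can be pushed in $W$ into box $j$. That tube either lies in $R$ or passes through box $1j$. So the path is homotopic in $W$ to a path in box $2$, followed by one in $R$, followed by one in box $3$.

Now $R$ meets boxes $2$ and $3$ in connected sets with a common point. With this as base point, $r$ carries the path into $\Phi_2\Phi_3\times\mathbb Z$. But the path is homotopic in $Z$ to one passing from $X_2$ to $X_3$ along $\Lambda_{23}$, and $r$ is the identity on $\pi_1(N)$. So $X_2$ meets $X_3$, a contradiction.

*Step 2. Two of the $L_{ij}$ coincide.*

Say $L_{12}=L_{13}$. Apply Lemma 5.3.2 to $X_1$ and this diagonal. The cluster $g(\Lambda_{23})$ meets all three blocks. We can arrange to be in this case whenever two of the blocks intersect.

*Step 3. The remaining case does not occur.*

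Suppose the blocks are pairwise disjoint and the $L_{ij}$ are distinct. Box $123$ is then nonempty, and we take the base point in it. We have a relation
$$b_1w_{12}b_2w_{23}b_3w_{31}=1,$$
where $b_i\in\Pi_i$, the element $w_{ij}$ comes from the tube of $L_{ij}$, and $w_{ij}\notin\Pi_i\Pi_j$.

Apply the retraction $r$ for $L_{12}$. By Lemma 5.1.1(b), it carries $w_{23}$ and $w_{31}$ into $\Phi_{123}\times\mathbb Z$. Hence $w_{12}\in\Phi_1\Phi_3\Phi_2\times\mathbb Z$. Absorbing the outer factors, we may assume $w_{12}\in\Pi_3$. Similarly we may assume $w_{23}\in\Pi_1$.

Normalize $L_{12}=L_1$ and write
$$\pi_1(W_{C_1})=\Pi_1*_{\mathbb Z}(\Phi'\times\mathbb Z),$$
where $\Phi'$ is generated by the radial loops around the cone points outside $C_1$. For $j=2,3$, the image $K_j$ of $\Pi_j$ is generated by $\Pi_{1j}$ and some of these loops.

Write the images of $b_2$ and $b_3$ as $\beta_2a_2$ and $a_3\beta_3$, with $a_j\in\Pi_{1j}$. Here $\beta_2$ is empty or ends with a $\Phi'$-syllable, and $\beta_3$ is empty or begins with one. The element $c=a_2w_{23}a_3$ lies in $\Pi_1\setminus\Pi_{13}$. So the word $\beta_2c\beta_3$ is reduced, and the relation shows that it lies in $K_3\Pi_1$.

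In a reduced word for an element of $K_3\Pi_1$, every nonterminal $\Pi_1$-syllable lies in $\Pi_{13}$. Hence $\beta_3$ is empty, and the image of $w_{12}$ lies in $\Pi_1K_2$. Since $r$ factors through $\pi_1(W_{C_1})$, we get $w_{12}\in\Pi_1\Pi_2$, a contradiction. ∎

## 6. Aspherical arrangements

### 6.1. Configuration spaces

**Theorem 6.1.1.** *Let $O$ be an oriented two-dimensional orbifold of finite type, with underlying surface $\Sigma$ and $k$ cone points. Then $F_n(O)$ is aspherical if*

1. *$\Sigma\ne S^2$, or*
2. *$\Sigma=S^2$, $k\ge3$ and $n\ge4$.*

*Proof.* The case $n=1$ is clear. Enclose two poles in a disk, and surround it by successive annuli, each containing one further pole.

In case (1), continue until all the poles are used. The last piece has no poles and is not a disk. In case (2), stop when two poles remain, so that the last piece is a disk with two poles.

Every piece is good, by Propositions 4.2.1, 4.2.2 and 5.4.1. Apply Propositions 3.2.2 and 3.1.1. ∎

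**Remark 6.1.2.** Let $O$ be an aspherical orbifold on $S^2$. The case $n=2$ follows from the branched covering results of [A2, PP].

When $n=3$ there is no circle with two poles on each side. If $k\ge4$ and all the $e_j$ are equal, then $M$ is itself an orbifold configuration space covered by Theorem 6.1.1. So $F_3(O)$ is aspherical in this case. We leave the other three-point cases open.

### 6.2. Examples

**Corollary 6.2.1.** *Let a finite group $G$ act faithfully and holomorphically on a compact Riemann surface $S$ of positive genus. For $n\ge4$, the variety*
$$\{u\in S^n\mid u_i\ne gu_j\text{ for all }i\ne j,\ g\in G\}$$
*is aspherical. In particular, its fundamental group is torsion-free and has a finite classifying space.*

*Proof.* It is a finite cover of $F_n(S/G)$. If the underlying surface of $S/G$ is a sphere, there are at least three cone points. ∎

**Corollary 6.2.2.** *Let $E$ be an elliptic curve.*

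1. *For every $n$, the complements in $E^n$ of the elliptic arrangements*
$$D_n:\ u_i=\pm u_j,\qquad\qquad B_n:\ u_i=\pm u_j,\quad u_i=0$$
*are aspherical.*
2. *Suppose $E$ has an automorphism of order $e\in\{2,3,4,6\}$ fixing $0$, and $p$ divides $e$. The complement in $E^n$ of the fixed divisors of the reflections in $G(e,p,n)$ is aspherical if $p<e$ or $n\ge4$.*

*Proof.* Each complement covers $F_n(O)$, where $O$ is $E/\mu_e$ with some cone points removed. At least one is removed for $B_n$, and also when $p<e$. Theorem 6.1.1 therefore gives all cases except $D_n$ with $n\le3$.

For $D_3$, use Remark 6.1.2. The complement for $D_2$ covers $(E\setminus\{0\})^2$ via $(u_1+u_2,u_1-u_2)$. ∎

**Example 6.2.3.** The orbifold $\mathbb C^*/(u\sim u^{-1})$ is a plane with two cone points of order two. Corollary 4.2.3 thus gives another proof of the $K(\pi,1)$ property for $\widetilde D_n$ [PS]. Removing one cone point gives $\widetilde B_n$ [CMS].

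**Example 6.2.4.** Let $\mathcal F=\{f_1,\dots,f_k\}$ be a generating set for an arrangement $\mathcal A$ in the sense of [CFR]. In the discriminantal bundle $E_n(\mathcal A,\mathcal F)$, fill in each locus $w_i=f_j(z)$ with cone order $e_j$. The result is the pullback of $\mathcal T\to F_k(\mathbb C)$ along $(f_1,\dots,f_k)$. Its fiber is $F_n(O)$, so it is aspherical whenever $\mathcal A$ is a $K(\pi,1)$ arrangement.
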